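\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\osc}{osc}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=*,itemsep=3pt}

\title[Hausdorff dimension of analytic one-frequency spectra]
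{Positive Hausdorff dimension of the spectrum for all analytic
one-frequency Jacobi operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We exhibit an explicit set of frequencies, of full measure and containing all
numbers of bounded type, for which every portion of the spectrum of every
analytic one-frequency Jacobi operator has positive Hausdorff dimension.
When the Lyapunov exponent vanishes on the spectrum, the dimension is at least
a constant divided by the upper L\'evy constant of the frequency. This covers
the critical almost Mathieu operator at the golden mean, the triangular
lattice, and the critical extended Harper operators.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The context}
This paper asks how thin the spectrum of a quasi-periodic Jacobi operator
\begin{equation}\label{eq:H}
 (H_\theta\psi)_n=c(\theta+n\alpha)\psi_{n+1}
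 +\overline{c(\theta+(n-1)\alpha)}\,\psi_{n-1}+v(\theta+n\alpha)\psi_n
\end{equation}
on $\ell^2(\Z)$ can be. The frequency $\alpha\in(0,1)$ is irrational, and
$c:\T\to\C$ and $v:\T\to\R$ are real analytic on $\T=\R/\Z$. We assume
$c\not\equiv0$, but $c$ may have zeros. We write $\Sigma$ for the spectrum,
which does not depend on $\theta$, and $L$ for the Lyapunov exponent. The
choice $c\equiv1$ gives Schr\"odinger operators, among them the critical almost
Mathieu operator (AMO), for which $v(\theta)=2\cos2\pi\theta$.

Where $L>0$, the density of states is H\"older continuous for almost every
$\alpha$. This is due to Goldstein and Schlag \cite{GS} for $c\equiv1$ and to
Tao \cite{Tao} in general, and it forces positive dimension. The difficulty
lies at the critical energies of Avila's global theory \cite{Av}, where $L=0$
and the spectrum can be a null set. The critical AMO has spectrum of measure
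zero for all irrational $\alpha$ \cite{Last,AK}. Becker, Jitomirskaya and
Krasovsky bounded its Hausdorff dimension by $1/2$ \cite{BJK}, and did the same
for all extended Harper operators with null spectrum \cite{BJK2}. Avila, Last,
Shamis and Zhou \cite{ALSZ} showed that the dimension for the critical AMO is
zero when $\alpha$ is exponentially well approximated by rationals. So any
lower bound needs an arithmetic condition.

Two lower bounds are available for the critical AMO. Helffer, Liu, Qu and Zhou
\cite{HLQZ} proved positivity of the dimension on a null set of frequencies with
large partial quotients, using the semiclassical analysis of \cite{HS}. Qu and
Wang \cite{QW} recently obtained an absolute lower bound for almost every
frequency. Their paper is the starting point of ours. Its proof rests on exact
identities for the Jacobi matrix with entries $2\sin\pi n\alpha$, and needs a
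positive proportion of partial quotients larger than $2047$. Neither result
covers the golden mean. For a general analytic potential, we have not found in
the literature any result that excludes a zero-dimensional spectrum.

\subsection{Main results}
Let $p_k/q_k$ be the convergents of $\alpha$. The upper L\'evy constant is
\[
 \Lambda(\alpha):=\limsup_{k\to\infty}\frac{\log q_k}{k}\ \ge\ \log\frac{1+\sqrt5}{2}.
\]
It equals $\pi^2/(12\log2)$ for a.e.\ $\alpha$. Let $\mathbb F$ be the set of
$\alpha$ such that $\Lambda(\alpha)<\infty$ and, for some $a>1$ and $b>0$,
\begin{equation}\label{eq:SDC}
 \|n\alpha\|_\T\ge\frac{b}{n(\log n)^a}\qquad(n\ge2).
\end{equation}
Then $\mathbb F$ has full measure and contains every frequency of bounded type.

\begin{theorem}\label{thm:main}
Let $\alpha\in\mathbb F$. Then for all analytic $c\not\equiv0$ and $v$, and every
open interval $I$ meeting $\Sigma$,
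\[
 \dim_H(\Sigma\cap I)>0 .
\]
\end{theorem}

The new part is the following statement, which does not need \eqref{eq:SDC}.

\begin{theorem}\label{thm:zero}
Assume $\Lambda(\alpha)<\infty$, and let $I$ be an open interval meeting $\Sigma$.
\begin{enumerate}
\item If $L=0$ on $\Sigma\cap I$, then $\dim_H(\Sigma\cap I)>0$.
\item If $L=0$ on $\Sigma$, then $\dim_H(\Sigma\cap I)\ge d/\Lambda(\alpha)$. The
constant $d>0$ depends only on $c$ and $v$, and is unchanged if either of them
is translated.
\end{enumerate}
\end{theorem}

The extended Harper operator with couplings $\lambda_1,\lambda_3\ge0$ and
$\lambda_2>0$ is given by
\[
 c(\theta)=\lambda_1e^{-2\pi i(\theta+\alpha/2)}+\lambda_2
 +\lambda_3e^{2\pi i(\theta+\alpha/2)},\qquad v(\theta)=2\cos2\pi\theta .
\]
If $\max\{\lambda_2,\lambda_1+\lambda_3\}\ge1$, then $L=0$ on $\Sigma$ by \cite{JM}.
This range contains all such couplings with null spectrum (see \cite{BJK2}), in
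particular the critical AMO $(0,1,0)$ and the triangular lattice $(1,1,0)$.

\begin{corollary}\label{cor:harper}
For extended Harper operators with $\max\{\lambda_2,\lambda_1+\lambda_3\}\ge1$,
there is $d=d(\lambda_1,\lambda_2,\lambda_3)>0$ such that
$\dim_H\Sigma\ge d/\Lambda(\alpha)$ for every irrational $\alpha$.
\end{corollary}

\begin{remark}
(i) For the couplings $(0,1,0)$ and a.e.\ $\alpha$, Corollary~\ref{cor:harper} is
the theorem of \cite{QW}. Our proof is independent of theirs.

(ii) Theorem~\ref{thm:main} is false for $C^\infty$ coefficients. Rieffel's
projections \cite{Ri} have the form \eqref{eq:H} with smooth $c$ and $v$, and
their spectrum is $\{0,1\}$.

(iii) We do not obtain a bound that is uniform in $c$ and $v$, and we do not
prove that the condition $\Lambda(\alpha)<\infty$ is necessary.
\end{remark}

Here is an outline of the proof. Where $L=0$ on $\Sigma$, the spectrum is the
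conformal preimage of the base of a comb. Each gap gives a tooth, located at
$m\alpha$ mod $1$, where $m$ is the label of the gap. A small dimension would
require every route to the base to pass through long narrow passages. A large
partial quotient can create many such passages. We show that one wide route
always remains, by proving two bounds on the labels of tall teeth. The first
forces a certain integer, formed from the label and the position, to change
across any long interval. The second prevents it from changing across a narrow
passage. We follow the places where it changes and obtain a Cantor set. Both
bounds come from one estimate for the decaying solutions at complex phases.

Several ideas are borrowed. The comb map goes back to Marchenko and Ostrovskii
\cite{MO}; see \cite{BDGL} for small quasi-periodic potentials. The use of
convexity in the imaginary part of the phase follows \cite{Av}. Gap labels are
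Chern numbers \cite{TKNN}, and \eqref{eq:levi} below is a form of the
inequality between Berry curvature and quantum metric \cite{Roy}. For the AMO,
the selection of wide bands at large partial quotients appears in \cite{HLQZ}.

We write $\C_+$ for the upper half-plane, $|J|$ for the length of an interval,
and $\av{u}{y}:=\int_0^1u(\theta+iy)\,d\theta$. We often use $q_{k+2}\ge2q_k$ and
$|q_k\alpha-p_k|<1/q_{k+1}$. All indices of convergents are at least $2$.

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Basic properties of the density of states}
Let $\cN$ be the integrated density of states, and put $\ell:=\av{\log|c|}{0}$.
The following facts are standard, also when $c$ has zeros; see the survey
\cite{MJ}. The function $\cN$ is continuous, the measure $d\cN$ has support
$\Sigma$, and the Thouless formula holds:
\begin{equation}\label{eq:thouless}
 L(E)=\int\log|E-u|\,d\cN(u)-\ell\ \ge0\qquad(E\in\C).
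\end{equation}
So $L$ is subharmonic, strictly increasing in $|\Im E|$, and concave on each gap.
Off $\Sigma$ it is harmonic and positive. On $\C_+$ define
\[
 \Theta(E):=1+\frac i\pi\Big(\int\log(E-u)\,d\cN(u)-\ell\Big),
\]
with the principal logarithm. Then $\Im\Theta=L/\pi$, and $\Re\Theta$ extends
continuously to $\R$, where it equals $\cN$. Since $\Re\Theta'>0$ on the convex
set $\C_+$, the map $\Theta$ is injective.

\subsection{Proof of Theorem~\ref{thm:main} by assuming Theorem~\ref{thm:zero}}
We use the following known result.

\begin{proposition}[Tao \cite{Tao}]\label{prop:tao}
Let $c\not\equiv0$ and $v$ be analytic, and let $\alpha$ satisfy \eqref{eq:SDC}.
If $E_0\in\R$ and $L(E_0)>0$, then $L$ is H\"older continuous on a real
neighborhood of $E_0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $L=0$ on $\Sigma\cap I$, apply Theorem~\ref{thm:zero}(1). Otherwise $L$ is
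H\"older continuous near some $E_0\in\Sigma\cap I$. By Privalov's theorem, so is
the conjugate function $\cN$ (compare \cite[Section~10]{GS}). The restriction of
$d\cN$ to a small neighborhood of $E_0$ is then a nonzero H\"older measure on
$\Sigma\cap I$, and the mass distribution principle gives the result.
\end{proof}

\section{Proof of Theorem~\ref{thm:zero}}\label{sec:comb}

\subsection{The setting}
From now on $\Lambda:=\Lambda(\alpha)<\infty$. Then
$\log q_{k+1}=O(k)=O(\log q_k)$, so $\alpha$ is Diophantine.

The function $|c|^2$ has a real analytic square root on $\R$. Replacing $c$ by
this root conjugates $H_\theta$ by a diagonal unitary. So we may assume that $c$
is real on $\R$ and that $c(z+1)=\epsilon c(z)$ with $\epsilon=\pm1$. Fix $h,M>0$
such that $c$ and $v$ are holomorphic and bounded by $M$ near $\{|\Im z|\le h\}$.
For $z$ in this strip, put
\[
 (H_z\psi)_n:=c(z+n\alpha)\psi_{n+1}+c(z+(n-1)\alpha)\psi_{n-1}+v(z+n\alpha)\psi_n .
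\]
If $\Phi$ is a holomorphic vector function on the strip whose norm is periodic,
then $\av{\log\|\Phi\|}{y}$ is convex in $y$. Hence, if $\|\Phi\|\le e^b$ and
$\av{\log\|\Phi\|}{0}\ge-b$, then
\begin{equation}\label{eq:lip}
 \big|\av{\log\|\Phi\|}{y}-\av{\log\|\Phi\|}{0}\big|\le2b|y|/h\qquad(|y|\le h).
\end{equation}

We may assume that $\Sigma\cap I$ contains no interval. Fix $E_*\in\Sigma\cap I$.
In case (1) of the theorem, let $D$ be the open disc with diameter $(e_1,e_2)$,
where $e_1<E_*<e_2$ and $e_1,e_2\in I\setminus\Sigma$. In case (2), let
$D:=\{|E|<3M+1\}$. In both cases $\partial D\cap\Sigma=\varnothing$ and $L=0$ on
$\Sigma\cap D$. Since $L$ is nonnegative and upper semicontinuous, it is
continuous on $\overline D$. Fix an open interval $I_0$ centered at $E_*$ such
that $\overline{I_0}\subset I$ and $B(E_*,9|I_0|)\subset D$.

\begin{lemma}\label{lem:strip}
There is $\kappa\in(0,1]$ such that, for all $E\in D\setminus\Sigma$ and
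$\gamma:=\kappa L(E)$,
\[
 2\gamma\le h,\qquad \av{\log|c|}{\gamma}\le\ell+\tfrac12L(E),\qquad
 H_z-E\text{ is invertible for }|\Im z|<2\gamma .
\]
In case \textup{(2)}, $\kappa$ depends only on $h$, $M$ and $\ell$.
\end{lemma}

\begin{proof}
The first two properties hold for small $\kappa$, by \eqref{eq:lip}. By
compactness we can also arrange that $H_z-E$ is invertible for $E\in\partial D$
and $|\Im z|\le2\kappa\max_{\overline D}L$. In case (2) this is automatic, since
$\|H_z\|\le3M$, and there $L\le\log(6M+1)-\ell$ on $\overline D$.

The number $\|(H_z-E)^{-1}\|\in(0,\infty]$ depends only on $\Im z$ and $E$. Indeed,
its reciprocal is continuous and invariant under $z\mapsto z+1$ and
$z\mapsto z+\alpha$. Fix $\eta>0$. On the compact set
$\mathcal K:=\{E\in\overline D:L(E)\ge\eta\}$, which misses $\Sigma$, put
\[
 R_s(E):=\|(H_{is(L(E)-\eta)}-E)^{-1}\|,\qquad |s|\le2\kappa .
\]
The set of $s$ for which $R_s$ is finite on $\mathcal K$ is open and contains $0$.
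For such $s$, the function $R_s$ is subharmonic in the interior of $\mathcal K$,
because $s(L-\eta)$ is locally the imaginary part of a holomorphic function. On
$\partial\mathcal K\subset\partial D\cup\{L=\eta\}$ it is bounded independently
of $s$. By the maximum principle the same bound holds on $\mathcal K$, so this set
of $s$ is also closed. Hence it is all of $[-2\kappa,2\kappa]$. Now let $\eta\to0$.
\end{proof}

In the rest of the paper, a \emph{constant} depends only on $h,M,\ell,\kappa$ and
$D$, and $X\lesssim Y$ means $X\le CY$ with a constant $C$. Thus in case (2),
constants depend only on $h$, $M$ and $\ell$.

\subsection{Two estimates for gap labels}
Let $G\subset I_0$ be a gap of $\Sigma$. Its \emph{height} is $\hgt(G):=\max_GL$.
By uniform continuity of $L$, only finitely many such gaps have height above a
given positive number. The \emph{label} $m(G)$ is the unique integer with
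$\cN(G)\equiv m(G)\alpha$ mod $1$; its existence is classical and is reproved in
Lemma~\ref{lem:label}. Put
\[
 B_k:=\sum_{j\ge k}\frac1{q_j}\log\frac{2q_{j+1}}{q_j}\ \ge\ \frac{\log 2}{q_k}.
\]
There are constants $K,C_1\ge1$ for which the following two lemmas hold.

\begin{lemma}\label{lem:size}
If $G\subset I_0$ is a gap with $\hgt(G)\ge KB_k$, then $|m(G)|\le C_1q_k$.
\end{lemma}

\begin{lemma}\label{lem:jump}
Let $t\ge KB_k$. Let $G<G'$ be gaps in $I_0$ of height at least $t$, such that all
gaps between them have height less than $t$. If $\nu:=\cN(G')-\cN(G)\le t$, then
\[
 |m(G')-m(G)|\le C_1q_k\sqrt{\nu/t}.
\]
\end{lemma}

They are proved in Sections~\ref{sec:size} and~\ref{sec:jump}. We set
\[
 C_2:=4C_1^2,\qquad A:=2C_1+3,\qquad t_k:=KB_k,
\]
and enlarge $K$ so that $t_k\ge3AC_2/q_k$.

\subsection{Channels}
A \emph{channel} is a pair $(J,t)$, where $J\subset\cN(I_0)$ is an open interval,
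$t>0$, and $L\le t$ on $\cN^{-1}(J)$. Note that $\cN^{-1}(J)\subset I_0$. Let
$w(J,t)\in\C$ have the midpoint of $J$ as real part and $t+|J|$ as imaginary part.

\begin{lemma}\label{lem:channel}
Let $(J,t)$ be a channel.
\begin{enumerate}
\item The half-strip $J\times(t,\infty)$ lies in $\Theta(\C_+)$. So we can define
the depth
\[
 \dep(J,t):=-\log\Im\Theta^{-1}(w(J,t)).
\]
\item $\log|\cN^{-1}(J)|\ge-\dep(J,t)-\pi-\pi t/|J|$.
\item If $(J',t')$ is a channel with $J'\subset J$, then
\[
 \dep(J',t')-\dep(J,t)\lesssim1+\log\frac{|J|}{|J'|}+\frac{|t-t'|}{|J'|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The open set $\Theta(\C_+)$ meets the half-strip, as one sees on a large
semicircle. Suppose $\Theta(E_n)$ tends to a point $w$ of the half-strip. Then
$(E_n)$ is bounded. A real limit point $x$ would satisfy $\cN(x)\in J$ and, by
upper semicontinuity, $L(x)\ge\pi\Im w>t$. This is impossible, so
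$w\in\Theta(\C_+)$. Connectedness gives (1).

(2) Let $J=(a,b)$. On $\{E\in\C_+:\Re\Theta(E)\in J\}$ consider the bounded
harmonic function
\[
 \sin\big(\pi(\Re\Theta-a)/|J|\big)\,e^{-\pi\Im\Theta/|J|}.
\]
It is at most $1$, and it tends to $0$ at every boundary point outside
$\cN^{-1}(J)$. So it is bounded by the harmonic measure of $\cN^{-1}(J)$ in
$\C_+$, which is at most $|\cN^{-1}(J)|/\Im E$. Evaluate at $\Theta^{-1}(w(J,t))$.

(3) The function $\Im\Theta^{-1}$ is positive and harmonic on $\Theta(\C_+)$. So
the gradient of its logarithm is at most $2$ divided by the distance to the
boundary. The segment from $w(J,t)$ to $w(J',t)$ has length at most $2|J|$. By (1),
the distance along it is at least the linear interpolation of $|J|/2$ and
$|J'|/2$. On the segment from $w(J',t)$ to $w(J',t')$, the distance is at least
$|J'|/2$. Integrate along the two segments.
\end{proof}

The next lemma finds the wide route through one step of the continued fraction.

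\begin{lemma}\label{lem:descent}
Let $(J,s)$ be a channel with $|J|\ge A/q_k$ and $s\ge t_{k+1}$. Then there is a
channel $(J',t_{k+1})$ with $J'\subset J$,
$|J'|\ge\min\{3A/q_{k+1},\,1/(4q_k)\}$ and
\[
 \dep(J',t_{k+1})-\dep(J,s)\lesssim1+\log\frac s{t_{k+1}}+\log\frac{|J|}{|J'|}+q_ks .
\]
\end{lemma}

\begin{proof}
Let $J=(a,b)$. To each point $\cN(G)\in J$ with $\hgt(G)\ge t_{k+1}$ attach the
integer
\[
 \iota(\cN(G)):=q_k\cN(G)-m(G)(q_k\alpha-p_k).
\]
By Lemma~\ref{lem:size}, it differs from $q_k\cN(G)$ by at most $C_1$. At the
endpoints put $\iota(a):=q_ka+C_1+1$ and $\iota(b):=q_kb-C_1-1$. Then
$\iota(b)>\iota(a)$.

Let $\tau_n:=2^nt_{k+1}$, and let $n_0$ be the least $n$ with $\tau_n>s$. The
points $\cN(G)$ with $\hgt(G)\ge\tau_n$ cut $J$ into finitely many open intervals,
which we call intervals of level $n$. The only interval of level $n_0$ is $J$.
The increment of $\iota$ across an interval is additive under subdivision. So we
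can choose $J=J_{n_0}\supset\dots\supset J_0$, where $J_n$ has level $n$ and
positive increment. Each $(J_n,\tau_n)$ is a channel.

\smallskip
\noindent\textbf{Claim.} $|J_n|\ge\min\{\tau_n/C_2,\,1/(4q_k)\}$.

\noindent$\lhd$ If $a$ or $b$ is an endpoint of $J_n$, positivity of the increment
gives $|J_n|>1/q_k$. Otherwise the increment is a positive integer. If the Claim
failed, Lemma~\ref{lem:jump} would bound this integer by
\[
 q_k|J_n|+C_1q_{k+1}\sqrt{|J_n|/\tau_n}\;|q_k\alpha-p_k|\le\tfrac14+\tfrac12,
\]
which is absurd.\hfill$\rhd$
\smallskip

Take $J':=J_0$. Apply Lemma~\ref{lem:channel}(3) along the chain
$(J,s),(J_{n_0},\tau_{n_0}),\dots,(J_0,\tau_0)$ and sum. The result follows from
$\tau_n/|J_n|\le C_2+4q_k\tau_n$ and $\tau_{n_0}\le2s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:zero}}
\begin{proof}
Choose $k_0$ with $3A/q_{k_0}\le|\cN(I_0)|$. Let $k_{n+1}$ be the least index with
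$q_{k_{n+1}}\ge12Aq_{k_n}$, and let $j_n$ be the largest index with
$12Aq_{j_n}\le q_{k_{n+1}}$. Then
\begin{equation}\label{eq:indices}
 k_n\le j_n<k_{n+1},\qquad k_{n+1}-k_n\lesssim1,\qquad
 q_{j_n}<12Aq_{k_n},\qquad q_{k_{n+1}}<12Aq_{j_n+1}.
\end{equation}
Put $r_n:=3A/q_{k_n}$, $s_0:=\max\{t_{k_0},\sup_{I_0}L\}$ and $s_{n+1}:=t_{j_n+1}$.
Since $t_k$ decreases, $s_n\ge t_{k_n}\ge s_{n+1}$.

We construct channels $(J,s_n)$ with $|J|=r_n$, called channels of generation $n$.
Start from any one of generation $0$. Given one of generation $n$, cut $J$ into
three equal parts. Each has length at least $A/q_{j_n}$, so
Lemma~\ref{lem:descent} applies to it with $k=j_n$. The resulting interval has
length at least $r_{n+1}$, and we shrink it to that length. This gives three
disjoint children $(J',s_{n+1})$. By Lemmas~\ref{lem:channel}(3)
and~\ref{lem:descent},
\[
 \dep(J',s_{n+1})-\dep(J,s_n)\lesssim
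 1+\log\frac{s_n}{s_{n+1}}+\log\frac{r_n}{r_{n+1}}+q_{j_n}s_n .
\]
For $n\ge1$, by \eqref{eq:indices}, both $q_{j_n}s_n$ and $s_n/r_n$ are
$\lesssim q_jB_j$, where $j=j_{n-1}+1\in(k_{n-1},k_n]$. Also
$r_n,s_n\ge1/q_{k_n}$. We sum over the generations and use
Lemma~\ref{lem:channel}(2). For every channel of generation $n$,
\begin{equation}\label{eq:length}
 -\log|\cN^{-1}(J)|\lesssim n+\log q_{k_n}+\sum_{j\le k_n}q_jB_j+O(1).
\end{equation}
Here and below, $O(1)$ may depend on all the data but not on the generation or
the channel. We have $\log q_k\le2\Lambda k+O(1)$ and
$q_j/q_{j+r}\le2^{-\lfloor r/2\rfloor}$. Telescoping in $j$ gives
\[
 \sum_{j\le k}q_jB_j\le\sum_{r\ge0}2^{-\lfloor r/2\rfloor}(k+\log q_{k+r+1})
 \lesssim\Lambda k+O(1).
\]
Since $k_n-k_0\lesssim n$, \eqref{eq:length} yields a constant $C_*$ with
\begin{equation}\label{eq:length2}
 |\cN^{-1}(J)|\ge e^{-C_*\Lambda n-O(1)} .
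\end{equation}

At each step keep only the left and right children. Along each infinite branch,
the sets $\Sigma\cap\overline{\cN^{-1}(J)}$ are nested, compact and nonempty. Send
the branch to the least point of their intersection, and let $\mu$ be the image
of the uniform Bernoulli measure. It is carried by $\Sigma\cap I$. If two branches
differ at generation $n$, their images are separated by the preimage of a
discarded middle child of generation at most $n$. So every interval shorter than
the right side of \eqref{eq:length2} has $\mu$-measure at most $2^{-n}$. By the
mass distribution principle,
\[
 \dim_H(\Sigma\cap I)\ge\frac{\log2}{C_*\Lambda}.
\]
In case (2), $C_*$ depends only on $h$, $M$ and $\ell$. This proves both parts.
\end{proof}

\section{Proof of Lemma~\ref{lem:size}}\label{sec:size}

Throughout this section, $E\in D\setminus\Sigma$, $L=L(E)$, $\gamma=\kappa L$ and
$|\Im z|<2\gamma$.

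\subsection{Two decaying solutions}
Define
\begin{align*}
 \mathcal S^-(z,E)&:=\{\psi\in\ell^2(\Z_{\le0}):((H_z-E)\psi)_n=0\text{ for }n\le-1\},\\
 \mathcal S^+(z,E)&:=\{\psi\in\ell^2(\Z_{\ge0}):((H_z-E)\psi)_n=0\text{ for }n\ge1\}.
\end{align*}
By Lemma~\ref{lem:strip}, these are kernels of holomorphic families of surjective
operators, so they form holomorphic vector bundles. The rank is one, as one sees
for real $z$ and nonreal $E$. A holomorphic line bundle on the product of an
annulus and a disc is trivial. So, locally in $E$ and on horizontal strips in $z$,
there are nowhere zero holomorphic sections $\Psi^\pm$ with
$\Psi^\pm_n(z+1)=\epsilon^n\Psi^\pm_n(z)$. The functions $f:=\Psi^-_0$,
$g:=\Psi^+_0$ and $\|\Psi^\pm\|$ are periodic.

Given $0\ne\psi\in\mathcal S^-(z,E)$, multiply it by $c(z)$ and append the value
$(E-v(z))\psi_0-c(z-\alpha)\psi_{-1}$ at the site $1$. After a shift, this is an
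element of $\mathcal S^-(z+\alpha,E)$. It is nonzero, for otherwise $\psi$ extended
by zero would lie in $\ker(H_z-E)$. We argue in the same way on the right. Hence
there are periodic holomorphic functions $\lambda,\tilde\lambda$ without zeros such
that, for $n\ge0$,
\begin{equation}\label{eq:shift}
 \lambda(z)\Psi^-_{-n-1}(z+\alpha)=c(z)\Psi^-_{-n}(z),\qquad
 \tilde\lambda(z)\Psi^+_{n+1}(z)=c(z)\Psi^+_n(z+\alpha),
\end{equation}
and
\begin{equation}\label{eq:end}
\begin{aligned}
 \lambda(z)f(z+\alpha)&=(E-v(z))f(z)-c(z-\alpha)\Psi^-_{-1}(z),\\
 \tilde\lambda(z-\alpha)g(z-\alpha)&=(E-v(z))g(z)-c(z)\Psi^+_1(z).
\end{aligned}
\end{equation}

The vector equal to $g\Psi^-$ on $\Z_{\le0}$ and to $f\Psi^+$ on $\Z_{\ge0}$ is mapped
by $E-H_z$ to a multiple $W(z)\delta_0$ of $\delta_0$. We cannot have $f=g=0$, since
$E-H_z$ would then map the two independent vectors $\Psi^\pm$, extended by zero,
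into $\C\delta_0$. So $W\ne0$. Dividing $\Psi^+$ by $W$, we always assume
$W\equiv1$. Equations \eqref{eq:shift} and \eqref{eq:end} give
\begin{equation}\label{eq:wronskian}
 \tilde\lambda(z)W(z)=\lambda(z)\tilde\lambda(z)f(z+\alpha)g(z)-c(z)^2f(z)g(z+\alpha)
 =\lambda(z)W(z+\alpha).
\end{equation}
Thus $\tilde\lambda=\lambda$. Also $fg=\langle\delta_0,(E-H_z)^{-1}\delta_0\rangle$.

Let $z=\theta$ be real and $E\in\C_+$. Let $H^\pm_\theta$ be the restrictions of
$H_\theta$ to $\Z_{\ge0}$ and $\Z_{\le0}$, and put
$M_\pm:=1/\langle\delta_0,(E-H_\theta^\pm)^{-1}\delta_0\rangle\in\C_+$. Then
$(E-H_\theta^-)\Psi^-=M_-f\delta_0$ and $(E-H_\theta^+)\Psi^+=M_+g\delta_0$. Therefore
\begin{equation}\label{eq:herglotz}
 -fg\in\C_+,\qquad M_-=\lambda(\theta)\frac{f(\theta+\alpha)}{f(\theta)},\qquad
 \|\Psi^-\|^2\|\Psi^+\|^2=|fg|^2\,\frac{\Im M_-\,\Im M_+}{(\Im E)^2}.
\end{equation}
Since $M_-$ is the limit of ratios of consecutive Dirichlet determinants, we have
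the complex form of the Thouless formula,
\begin{equation}\label{eq:cthouless}
 \av{\log M_-}{0}=\int\log(E-u)\,d\cN(u)=L+\ell+i\pi(1-\Re\Theta(E)).
\end{equation}
It follows that $\lambda$ has winding number zero, and that
\begin{equation}\label{eq:meanlambda}
 \av{\log|\lambda|}{y}=L+\ell .
\end{equation}
Both facts extend to all $E\in D\setminus\Sigma$ by symmetry and continuity.

For $E\in\C_+$, call $\Psi^-$ \emph{principal} if $f$ has winding number zero on
$\T$. For real $E$, call it principal if it is the value at $E$ of a local
holomorphic family that is principal in $\C_+$. Any section becomes principal
after multiplication by a suitable $e^{2\pi inz}$. Principal sections are unique
up to a factor $e^{\chi}$, with $\chi$ periodic and holomorphic. Put
\[
 T_\pm(y,E):=\av{\log\|\Psi^\pm\|}{y},\qquad T:=T_-+T_+ .
\]
The sum $T$ does not depend on the choice of $\Psi^-$. For a function $\Phi$ of
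$z$, write $\Phi^*(z):=\overline{\Phi(\bar z)}$.

\begin{lemma}\label{lem:label}
Let $E$ lie in a gap $G$, and let $\Psi^-$ be principal. Then
$(\Psi^-)^*=\xi\Psi^-$, where $\xi$ is periodic, has no zeros, and has winding
number $-m(G)$. Moreover,
\[
 T_-(-y,E)-T_-(y,E)=2\pi m(G)y .
\]
\end{lemma}

\begin{proof}
Since $E$ is real, $(\Psi^-)^*$ is another nowhere zero section, which gives $\xi$.
Let $-m$ be its winding number. By \eqref{eq:shift},
$\lambda^*(z)=\lambda(z)\xi(z)/\xi(z+\alpha)$. By \eqref{eq:herglotz},
\eqref{eq:cthouless} and continuity,
$\av{\log\lambda}{0}\equiv L+\ell+i\pi(1-\cN(G))$ mod $2\pi i$. Taking the means of
the logarithms, we get $\cN(G)\equiv m\alpha$ mod $1$. So $m=m(G)$. Finally
$|\xi|=1$ on $\R$, so $\av{\log|\xi|}{y}=2\pi my$.
\end{proof}

For a fixed $E$, we also need a second normalization.

\begin{lemma}\label{lem:flat}
After multiplying $\Psi^-$ by $e^{\chi}$ and $\Psi^+$ by $e^{-\chi}$, with $\chi$
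periodic and holomorphic on $|\Im z|<\gamma$, the following holds on this strip.
The ratio $\lambda^*/\lambda$ is constant, and $\rho:=c/\lambda$ satisfies
\begin{equation}\label{eq:rho}
 |\rho|\le e^{-L/2},\qquad \av{\log|\rho|}{y}\ge-L .
\end{equation}
\end{lemma}

\begin{proof}
The Poisson integral of $\log|c|$ in the strip $|\Im z|<\gamma$ majorizes
$\log|c|$. It is periodic and even in $\Im z$. So it equals $\Re\varphi$, where
$\varphi$ is holomorphic, periodic and real on $\R$. By Lemma~\ref{lem:strip},
$\av{\varphi}{0}=\av{\log|c|}{\gamma}\le\ell+L/2$. The factor $e^\chi$ multiplies
$\lambda$ by $e^{\chi(z)-\chi(z+\alpha)}$. Since $\alpha$ is Diophantine, Fourier
series give a $\chi$ for which $\lambda=\lambda_0e^{\varphi}$ with $\lambda_0$
independent of $z$. By \eqref{eq:meanlambda}, $|\lambda_0|\ge e^{L/2}$, which is the
first bound. The second follows from \eqref{eq:meanlambda}, since
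$\av{\log|c|}{y}$ is even and convex, and hence at least $\ell$.
\end{proof}

With this normalization, define the convex functions
\[
 a_\pm(y):=\max_\theta\log\|\Psi^\pm(\theta+iy)\|,\qquad F:=a_-+a_+\qquad(|y|<\gamma).
\]

\subsection{The key estimate}
Fix $N\ge1$ and write $\rho_n:=\rho(z+n\alpha)$. Define $x,x'\in\C^{N+1}$ by
\begin{equation}\label{eq:xx}
 x_j:=\Psi^-_{j-N}(z+N\alpha)=f(z+j\alpha)\prod_{j\le n<N}\rho_n,\qquad
 x'_j:=\Psi^+_j(z)=g(z+j\alpha)\prod_{0\le n<j}\rho_n ,
\end{equation}
where $0\le j\le N$. Let $\omega_N(z):=x'\wedge x$, with coordinates
$\omega_{ij}=x'_ix_j-x'_jx_i$ for $i<j$. By \eqref{eq:wronskian},
$\omega_{i,i+1}=\lambda(z+i\alpha)^{-1}\prod_{n\ne i}\rho_n$. As a function of $j$,
$\omega_{ij}$ solves the eigenvalue equation and vanishes at $j=i$. Hence
$\omega_N=\Omega_N/\prod_{0\le n<N}\lambda(z+n\alpha)$, where
\[
 (\Omega_N)_{ij}=\det\big(E-H_z|_{\{i+1,\dots,j-1\}}\big)
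 \prod_{n\in[0,N)\setminus[i,j)}c(z+n\alpha).
\]
The point is that $\Omega_N$ is holomorphic for all $E\in\C$ and $|\Im z|\le h$. Put
\[
 U_N(y,E):=\av{\log\|\Omega_N\|}{y}-N\ell .
\]
This function is subharmonic in $E$. At $y=0$ it is nondecreasing in $|\Im E|$,
because the determinants have real zeros. For $E\in D$ we have
$\log\|\Omega_N\|\lesssim N$, and the entry $(0,1)$ gives
$\av{\log\|\Omega_N\|}{0}\ge(N-1)\ell$. So \eqref{eq:lip} gives
\begin{equation}\label{eq:Ulip}
 |U_N(y,E)-U_N(0,E)|\lesssim N|y|\qquad(E\in D,\ |y|\le h).
\end{equation}
The same bound holds if $\Omega_N$ is replaced by its row $i=0$. By
\eqref{eq:meanlambda} and $\|\omega_N\|\le\|x\|\|x'\|$,
\begin{equation}\label{eq:easy}
 U_N(y,E)-NL=\av{\log\|\omega_N\|}{y}\le T(y,E)\le F(y).
\end{equation}
The key estimate says that these inequalities can almost be reversed.

\begin{lemma}\label{lem:key}
There are constants $K_0,C_0\ge2$ such that, if $L\ge K_0B_k$ and $q=q_k$, then
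for $|y|\le\gamma/4$,
\[
 |F(y)-F(0)|\le C_0qL,\qquad F(y)\le U_{3q}(y,E)-3qL+C_0qL .
\]
\end{lemma}

Its proof is postponed to Section~\ref{sec:key}. Note that the hypothesis
implies $qL\ge1$.

\subsection{Proof of Lemma~\ref{lem:size}}
\begin{proof}
We require $K\ge K_0$. Take $E\in G$ with $L=\hgt(G)$. Write $m=m(G)$, $q=q_k$ and
$N=3q$. Choose $\Psi^-$ principal and normalized as in Lemma~\ref{lem:flat}. For
$z=\theta+iy$ with $|y|\le\gamma/4$, put
\[
 Z(z):=|f(z)|e^{-a_-(y)}+|g(z)|e^{-a_+(y)} .
\]

\noindent\textbf{Claim.} $\av{\log Z}{y}-\av{\log Z}{0}\lesssim qL$.

\noindent$\lhd$ Let $w:=x'_0x-x_0x'$, which is the row $i=0$ of $\omega_N$. Then
$\|w\wedge x'\|=|x_0'|\|\omega_N\|$ and $\|w\wedge x\|=|x_0|\|\omega_N\|$. We have
$x'_0=g$, $x_0=f\prod_{n<N}\rho_n$, $\|x\|\le e^{a_-(y)}$ and
$\|x'\|\le e^{a_+(y)}$. Therefore
\[
 \|w\|e^{-F(y)}\le Z\le\frac{2\|w\|}{\|\omega_N\|\prod_{n<N}|\rho_n|}.
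\]
Use the upper bound at height $y$ and the lower bound at height $0$. By
\eqref{eq:rho}, \eqref{eq:easy} and Lemma~\ref{lem:key},
\[
 \av{\log Z}{y}-\av{\log Z}{0}\le
 \av{\log\|w\|}{y}-\av{\log\|w\|}{0}+\log2+(3+2C_0)qL .
\]
By \eqref{eq:meanlambda} and the row version of \eqref{eq:Ulip}, the difference on
the right is $\lesssim N|y|\lesssim qL$.\hfill$\rhd$
\smallskip

Since $\lambda^*/\lambda$ is constant, the function $\xi$ of Lemma~\ref{lem:label}
is a constant multiple of $e^{-2\pi imz}$. After multiplying $\Psi^\mp$ by
reciprocal unimodular constants, we have $\xi=e^{-2\pi imz}$. Since $W\equiv1$,
also $(\Psi^+)^*=\xi^{-1}\Psi^+$. Thus $e^{-\pi imz}\Psi^-$ and $e^{\pi imz}\Psi^+$
are real on $\R$. So the convex functions $a_-(y)+\pi my$ and $a_+(y)-\pi my$ are
even. Their sum is $F$, so on $|y|\le\gamma/4$ each exceeds its value at $0$ by at
most $C_0qL$. Hence the holomorphic function
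\[
 X(z):=e^{-a_-(0)}e^{-\pi imz}f(z)+ie^{-a_+(0)}e^{\pi imz}g(z)
\]
satisfies
\begin{equation}\label{eq:XZ}
 |X|\le e^{C_0qL}Z\quad\text{for }|y|\le\gamma/4,\qquad
 |X|\ge Z/\sqrt2>0\quad\text{on }\R .
\end{equation}

On $\R$, the function $e^{-\pi im\theta}X$ equals
$Y:=e^{-a_-(0)}\bar f+ie^{-a_+(0)}g$. Move $E$ slightly into $\C_+$ along a principal
family, keeping the two coefficients fixed. By \eqref{eq:herglotz},
$\Re(fY)>0$ there, so $Y$ has winding number zero. By continuity the same is true
at the real energy $E$. The convex function $\av{\log|e^{-\pi imz}X|}{y}$ therefore
has derivative zero at $y=0$, which gives
\[
 -\pi my\le\av{\log|X|}{y}-\av{\log|X|}{0}.
\]
Take $y=\pm\gamma/4$. By \eqref{eq:XZ} and the Claim, $|m|\gamma\lesssim qL$. Since
$\gamma=\kappa L$, we get $|m|\lesssim q$.
\end{proof}

\section{Proof of Lemma~\ref{lem:jump}}\label{sec:jump}

We extend the gap label to a function $S$ of complex energies and bound its
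Dirichlet integral. We then integrate $\nabla S$ along the level curves of $L$
that join $G$ to $G'$. Write $q=q_k$ and $U=U_{3q}$. Put
\[
 \eta:=\frac1{2C_0+2},\qquad y_0:=\frac{\kappa\eta t}{16},\qquad
 \mathcal O:=\{E\in D:L(E)>\eta t/2\}.
\]
We require $K\ge2K_0/\eta$. Then $qt\ge1$, Lemma~\ref{lem:key} applies at each
$E\in\mathcal O$, and $y_0\le\kappa L(E)/8$ there. By that lemma and
\eqref{eq:easy}, the convex function $T(\cdot,E)$ has oscillation
$\lesssim qL(E)$ on $|y|\le\kappa L(E)/4$. So for $E\in\mathcal O$ and $|y|\le y_0$,
\begin{equation}\label{eq:TU}
 |\partial_yT|\lesssim q,\qquad 0\le T-U+3qL\le C_0qL .
\end{equation}

\subsection{The region between the two gaps}
Let $E_1$ be the last point of $G$, and $E_2$ the first point of $G'$, at which
$L=t$. Then $L<t$ on $(E_1,E_2)$. Put $R:=E_2-E_1$ and $E_0:=(E_1+E_2)/2+iR$. Let
$\mathcal Q$ be the closed axis-parallel square of side $10R$ centered at
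$\Re E_0$. By the choice of $I_0$, it lies in $D$. Define
\[
 \mathcal U:=\{E\in\C_+:E_1<\Re E<E_2,\ t/2<L(E)<t\}.
\]

\begin{lemma}\label{lem:geometry}
We have $L(s+iR)\ge t$ for $s\in[E_1,E_2]$. In particular $E_0\in\mathcal O$ and
$\mathcal U\subset B(E_0,2R)$. Moreover, $L\lesssim t$ on $\mathcal Q$.
\end{lemma}

\begin{proof}
Write $s=(1-\sigma)E_1+\sigma E_2$. For every real $u$,
\[
 \log|s+iR-u|\ge(1-\sigma)\log|E_1-u|+\sigma\log|E_2-u| .
\]
This follows from concavity if $u\notin(E_1,E_2)$, and from $|E_j-u|\le R$
otherwise. Integration against $d\cN$ gives the first assertion.

Let $P(u)$ be the average of $\log|s-u|$ over $s\in[E_1,E_2]$, and let $P_0(u)$ be
its average over the two endpoints. There are absolute constants $C,C'$ with
\[
 \log|E_0-u|-P(u)\le C\big(P(u)-P_0(u)\big)+C'\mathbf 1_{[E_1,E_2]}(u).
\]
To check this, rescale to $[E_1,E_2]=[-1,1]$. The left side is bounded and is
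$O(u^{-2})$. The function $P-P_0$ is bounded below, is positive for $|u|>1$, tends
to $+\infty$ at $\pm1$, and is asymptotic to $1/(3u^2)$ at infinity.

Now integrate against $d\cN$. The average of $L$ on $[E_1,E_2]$ is at most
$t=L(E_1)=L(E_2)$, so $L(E_0)\le t+C'\nu\lesssim t$. Harnack's inequality extends
this bound to the top side of $\mathcal Q$. Monotonicity in $|\Im E|$ extends it
to all of $\mathcal Q$.
\end{proof}

\begin{lemma}\label{lem:mass}
For $|y|\le y_0$, we have $\iint_{\mathcal U}\Delta_ET(y,\cdot)\lesssim qt$.
\end{lemma}

\begin{proof}
The function $V_0:=T(y,\cdot)+4qL-qt/2$ is subharmonic on $\mathcal O$. By
\eqref{eq:TU},
\[
 qL-qt/2\le V_0-U(y,\cdot)\le(C_0+1)qL-qt/2 .
\]
So $V_0\le U$ where $L\le\eta t$, and $V_0\ge U$ where $L\ge t/2$. Define
$V:=\max\{V_0,U(y,\cdot)\}$ on $\mathcal O$ and $V:=U(y,\cdot)$ on
$D\setminus\mathcal O$. Then $V$ is subharmonic on $D$, and $\Delta V=\Delta_ET$ on
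$\mathcal U$. By Lemma~\ref{lem:geometry} and \eqref{eq:Ulip},
$|V-U(0,\cdot)|\lesssim qt$ on $\mathcal Q$.

The maximum of $U(0,\cdot)$ on $\mathcal Q$ is attained at a point $E$ of the top
side. The functions $-fg$ and $M_\pm$ map $\C_+$ to itself. So \eqref{eq:herglotz}
and the Schwarz--Pick lemma give $|T(0,E)-T(0,E_0)|\lesssim1$. By \eqref{eq:easy} at
$E$ and \eqref{eq:TU} at $E_0$, we get $U(0,E)-U(0,E_0)\lesssim qt$. Hence
$\sup_{\mathcal Q}V-V(E_0)\lesssim qt$. Since $B(E_0,4R)\subset\mathcal Q$, Jensen's
formula shows that the Riesz mass of $V$ in $B(E_0,2R)$ is $\lesssim qt$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:jump}}
\begin{proof}
For $E\in\mathcal O$ with $\Im E\ge0$, take $\Psi^-$ principal and put
\[
 S(E):=\frac{T_-(-y_0,E)-T_-(y_0,E)}{2\pi y_0}.
\]
This does not depend on the principal section, and it is smooth up to the real
axis. By Lemma~\ref{lem:label}, at a real point it equals the label of the gap
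containing that point.

Locally, $T_\pm$ are smooth plurisubharmonic functions of $(z,E)$ that do not
depend on $\Re z$. Positivity of their Levi forms gives
\begin{equation}\label{eq:levi}
 |\nabla_E\partial_yT_-|^2\le\partial_y^2T_-\cdot\Delta_ET_-
 \le\partial_y^2T\cdot\Delta_ET .
\end{equation}
By \eqref{eq:TU}, $\int_{-y_0}^{y_0}\partial_y^2T\,dy\lesssim q$. So the
Cauchy--Schwarz inequality and Lemma~\ref{lem:mass} give
\begin{equation}\label{eq:dirichlet}
 \iint_{\mathcal U}|\nabla S|^2\lesssim\frac q{y_0^2}\int_{-y_0}^{y_0}
 \Big(\iint_{\mathcal U}\Delta_ET\Big)dy\lesssim\frac{q^2t}{y_0}\lesssim q^2 .
\end{equation}

Fix $s\in(t/2,t)$. Each component of $\{L<s\}\cap[E_1,E_2]$ meets $\Sigma$, by
concavity of $L$ on gaps. So there are finitely many components, by uniform
continuity. Over each of them, the level set $\Gamma_s:=\{L=s\}\cap\mathcal U$ is a
smooth graph joining its two endpoints. The first graph starts in $G$ and the last
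ends in $G'$. Each of the others starts in the gap where the previous one ends.
Along these graphs $\Re\Theta$ is monotone, and $|\nabla L|=\pi|\Theta'|$. Hence
\[
 |m(G')-m(G)|\le\int_{\Gamma_s}|\nabla S|,\qquad
 \int_{\Gamma_s}|\nabla L|=\pi\nu .
\]
Integrate in $s$. By the coarea formula and \eqref{eq:dirichlet},
\[
 \frac t2\,|m(G')-m(G)|\le\iint_{\mathcal U}|\nabla S||\nabla L|
 \lesssim q\Big(\iint_{\mathcal U}|\nabla L|^2\Big)^{1/2}
 =q\sqrt{\frac{\pi\nu t}{2}}.\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{lem:key}}\label{sec:key}

We fix $E\in D\setminus\Sigma$ and the normalization of Lemma~\ref{lem:flat}, and
drop $E$ from the notation. We first reverse \eqref{eq:easy} with an error that
involves the slope of $F$. Since $U_N$ varies slowly, this bounds the oscillation
of $F$ by a fraction of its oscillation on a slightly larger interval, plus a
controlled term. An iteration then removes the dependence on the slope.

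\subsection{A conditional estimate}
We use two elementary facts. First, if $q=q_j$, then any $q$ consecutive points of
an orbit of the rotation come within $1/q$ of every point of $\T$. This follows
from the three distance theorem. Second, if $u\le0$ is subharmonic on $B(z_0,2r)$,
then
\begin{equation}\label{eq:segment}
 \frac1r\int_{-r}^r|u(z_0+s)|\,ds\le C|u(z_0)|
\end{equation}
with an absolute constant $C$. By the Riesz representation and Harnack's
inequality, it suffices to check this for a Green function of the disc. If its
pole is outside $B(z_0,3r/2)$, use Harnack's inequality again. Otherwise the left
side is bounded and $|u(z_0)|\ge\log(4/3)$.

\begin{lemma}\label{lem:reverse}
There is an absolute constant $C_3$ with the following property. Let $q=q_j$,
$\delta\ge1$ and $|y|+4/q<\gamma$. Assume that $F$ is $\delta q$-Lipschitz on
$[y-4/q,y+4/q]$. Then for every integer $N\ge2q+C_3\delta/L$,
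\[
 F(y)\le U_N(y)-NL+C_3\delta+3qL .
\]
\end{lemma}

\begin{proof}
In this proof, $C$, $C'$ and $C''$ are absolute constants.

\smallskip
\noindent\textbf{Claim.} There are $N_0\in(N-2q,N-q]$ and $z_0$ with $\Im z_0=y$
such that
\[
 \log\|\omega_{N_0}(z_0)\|\ge F(y)-C'\delta .
\]

\noindent$\lhd$ Let $\sigma_\pm$ be the right derivatives of $a_\pm$ at $y$. The two
functions $a_\pm(y')-a_\pm(y)-\sigma_\pm(y'-y)$ are nonnegative, and their sum is at
most $8\delta$ for $|y'-y|\le4/q$. So the subharmonic functions
\[
 u_\pm(z):=\log\|\Psi^\pm(z)\|-a_\pm(y)-\sigma_\pm(\Im z-y)
\]
are at most $8\delta$ on $|\Im z-y|\le4/q$. On the line $\Im z=y$ they are
nonpositive, and they vanish at some points $z_\pm$. Applying \eqref{eq:segment}
to $u_\pm-8\delta$ gives
\[
 q\int_{-2/q}^{2/q}|u_\pm(z_\pm+s)|\,ds\le C\delta .
\]
Choose $N_0\in(N-2q,N-q]$ with $\|z_++N_0\alpha-z_-\|_\T\le1/q$. Averaging over
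$|s|\le1/q$, we find $z_0=z_++s$ such that
\[
 P_+:=\|\Psi^+(z_0)\|\ge e^{a_+(y)-C\delta},\qquad
 P_-:=\|\Psi^-(z_0+N_0\alpha)\|\ge e^{a_-(y)-C\delta}.
\]

Let $N_1:=\lfloor N_0/2\rfloor$, so that $N_1\ge C_3\delta/(2L)$. By \eqref{eq:shift}
and \eqref{eq:rho}, the part of $\Psi^+(z_0)$ on the sites $n\ge N_1$ has norm at
most $e^{-N_1L/2+a_+(y)}$. If $C_3$ is large, this is at most $P_+/10$. Likewise,
the part of $\Psi^-(z_0+N_0\alpha)$ on the sites $n\le-N_1$ has norm at most
$P_-/10$. Now keep only the coordinates $\omega_{ij}=x_i'x_j-x_j'x_i$ with $i<N_1$
and $j>N_0-N_1$. On this block the first term has norm at least $0.99P_+P_-$, and
the second has norm at most $0.01P_+P_-$. Thus
$\|\omega_{N_0}(z_0)\|\ge P_+P_-/2$.\hfill$\rhd$
\smallskip

The subharmonic function $u:=\log\|\omega_{N_0}\|-F(y)$ is at most $4\delta$ on
$|\Im z-y|\le4/q$. So the Claim and \eqref{eq:segment} give
\begin{equation}\label{eq:cell}
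 q\int_{-1/q}^{1/q}|u(z_0+s)|\,ds\le C''\delta .
\end{equation}
For $z=\theta+iy$, let $r=r(\theta)\in[0,q)$ be the least integer with
$\|z+r\alpha-z_0\|_\T\le1/q$. Restrict the vectors \eqref{eq:xx} for $(z,N)$ to the
sites $r,\dots,r+N_0$. We obtain multiples of the vectors for $(z+r\alpha,N_0)$, and
so
\[
 \|\omega_N(z)\|\ge\|\omega_{N_0}(z+r\alpha)\|
 \prod_{n\in[0,N)\setminus[r,r+N_0)}|\rho_n| .
\]
The indices in the product lie in $[0,q)\cup(N-2q,N)$. This set does not depend on
$\theta$ and has at most $3q$ elements. By \eqref{eq:rho}, the logarithm of the
product has mean at least $-3qL$. Since $r$ takes at most $q$ values,
\eqref{eq:cell} gives $\int_0^1|u(z+r\alpha)|\,d\theta\le C''\delta$. Hence
$\av{\log\|\omega_N\|}{y}\ge F(y)-C''\delta-3qL$. By \eqref{eq:easy}, the lemma holds
once $C_3\ge C''$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}
\begin{proof}
For $0<s<\gamma$, let $\osc(s)<\infty$ be the oscillation of $F$ on $[-s,s]$. Let
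$K_1\ge8$, let $j\ge k$, and assume $s':=s+K_1/q_j<\gamma$. By convexity, $F$ is
Lipschitz on $[-s-4/q_j,s+4/q_j]$ with constant $2q_j\osc(s')/K_1$. So
Lemma~\ref{lem:reverse} applies at every $|y|\le s$, with
\[
 \delta=1+2\osc(s')/K_1,\qquad N=\lceil2q_j+C_3\delta/L\rceil .
\]
Together with \eqref{eq:easy} and \eqref{eq:Ulip}, it gives
\[
 \osc(s)\lesssim N\gamma+\delta+q_jL\lesssim\delta+q_jL .
\]
The implied constant does not depend on $K_1$, and $q_jL\ge1$. So we can fix
constants $K_1$ and $C_4$ such that
\begin{equation}\label{eq:iterate}
 \osc(s)\le\tfrac14\osc(s+K_1/q_j)+C_4q_jL .
\end{equation}

Start at $s=\gamma/2$. For $j=k,k+1,\dots$ in turn, apply \eqref{eq:iterate} exactly
$n_j:=\lceil\log_2(2q_{j+1}/q_j)\rceil$ times. The total increase of $s$ is
\[
 K_1\sum_{j\ge k}\frac{n_j}{q_j}\le3K_1B_k\le\frac\gamma4,
\]
provided $K_0\ge12K_1/\kappa$. Since $\osc(3\gamma/4)$ is finite, the remainder
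tends to zero. Since $4^{-n_j}\le q_j/(2q_{j+1})$, we obtain
\[
 \osc(\gamma/2)\le\frac43C_4L\sum_{j\ge k}q_j\,4^{-(n_k+\dots+n_{j-1})}
 \le\frac83C_4q_kL .
\]
This is the first assertion.

By convexity, $F$ is now $\delta q_k$-Lipschitz on $|y|\le3\gamma/8$, where
$\delta\ge1$ is a constant that does not depend on $K_0$. Recall that
$q_kL\ge K_0\log2$. Enlarging $K_0$, we get $4/q_k\le\gamma/8$ and
$C_3\delta/L\le q_k$. Then Lemma~\ref{lem:reverse} applies for $|y|\le\gamma/4$ with
$N=3q_k$, and it gives the second assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Av} A. Avila, \emph{Global theory of one-frequency Schr\"odinger
operators}, Acta Math. \textbf{215} (2015).

\bibitem{AK} A. Avila and R. Krikorian, \emph{Reducibility or nonuniform
hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math.
\textbf{164} (2006).

\bibitem{ALSZ} A. Avila, Y. Last, M. Shamis and Q. Zhou, \emph{On the abominable
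properties of the almost Mathieu operator with well approximated frequencies},
Duke Math. J. \textbf{173} (2024); arXiv:2110.07974.

\bibitem{BJK} S. Becker, S. Jitomirskaya and I. Krasovsky, \emph{Critical almost
Mathieu operator: hidden singularity, gap continuity, and the Hausdorff dimension
of the spectrum}, arXiv:1909.04429.

\bibitem{BJK2} S. Becker, S. Jitomirskaya and I. Krasovsky, \emph{Hidden
singularity and fractal dimensions for extended Harper operators},
arXiv:2610.35822.

\bibitem{BDGL} I. Binder, D. Damanik, M. Goldstein and M. Luki\'c, \emph{Comb
domains of Schr\"odinger operators with small quasiperiodic potentials},
arXiv:2504.04200.

\bibitem{GS} M. Goldstein and W. Schlag, \emph{H\"older continuity of the
integrated density of states for quasi-periodic Schr\"odinger equations and
averages of shifts of subharmonic functions}, Ann. of Math. \textbf{154} (2001).

\bibitem{HLQZ} B. Helffer, Q. Liu, Y. Qu and Q. Zhou, \emph{Positive Hausdorff
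dimensional spectrum for the critical almost Mathieu operator}, Comm. Math. Phys.
\textbf{368} (2019).

\bibitem{HS} B. Helffer and J. Sj\"ostrand, \emph{Semi-classical analysis for
Harper's equation III: Cantor structure of the spectrum}, M\'em. Soc. Math. France
\textbf{39} (1989).

\bibitem{JM} S. Jitomirskaya and C. A. Marx, \emph{Analytic quasi-periodic
cocycles with singularities and the Lyapunov exponent of extended Harper's model},
Comm. Math. Phys. \textbf{316} (2012); erratum, \textbf{317} (2013).

\bibitem{Last} Y. Last, \emph{Zero measure spectrum for the almost Mathieu
operator}, Comm. Math. Phys. \textbf{164} (1994).

\bibitem{MO} V. A. Marchenko and I. V. Ostrovskii, \emph{A characterization of the
spectrum of the Hill operator}, Mat. Sb. \textbf{97} (1975).

\bibitem{MJ} C. A. Marx and S. Jitomirskaya, \emph{Dynamics and spectral theory of
quasi-periodic Schr\"odinger-type operators}, Ergodic Theory Dynam. Systems
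\textbf{37} (2017).

\bibitem{QW} Y. Qu and P. Wang, \emph{Almost sure lower bound for the Hausdorff
dimension of the spectrum of critical AMO}, arXiv:2611.33930.

\bibitem{Ri} M. A. Rieffel, \emph{$C^*$-algebras associated with irrational
rotations}, Pacific J. Math. \textbf{93} (1981).

\bibitem{Roy} R. Roy, \emph{Band geometry of fractional topological insulators},
Phys. Rev. B \textbf{90} (2014), 165139.

\bibitem{Tao} K. Tao, \emph{H\"older continuity of Lyapunov exponent for
quasi-periodic Jacobi operators}, Bull. Soc. Math. France \textbf{142} (2014);
arXiv:1108.3747.

\bibitem{TKNN} D. J. Thouless, M. Kohmoto, M. P. Nightingale and M. den Nijs,
\emph{Quantized Hall conductance in a two-dimensional periodic potential}, Phys.
Rev. Lett. \textbf{49} (1982).

\end{thebibliography}
\end{document}
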